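\documentclass[a4paper,11pt]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs,enumitem}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\setlist[enumerate]{label=(\roman*),itemsep=1pt}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\mk}{\operatorname{mark}}
\newcommand{\lst}{\operatorname{list}}
\newcommand{\mix}{\operatorname{mix}}
\newcommand{\cl}{\operatorname{cl}}
\newcommand{\weak}{\mathrm{weak}}
\newcommand{\strong}{\mathrm{strong}}

\title{Cuckoo Hashing with Arbitrary Hash Functions\\ and Arbitrarily Small Slack}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
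Guarantees for cuckoo hashing come in two kinds. Constant time bounds up to the load threshold assume random hash functions. Sublogarithmic bounds for arbitrary hash functions and deletions, known from dynamic graph orientation, assume buckets that are a constant factor larger than necessary.

We remove both assumptions at once. Take any constant number of arbitrary hash functions, any bucket size (including $1$) and any constant $\eps>0$. Fix a sequence of insertions and deletions during which there are at most $m$ keys, and these always fit fractionally into a $1-\eps$ share of each bucket. We maintain a placement in expected amortised time $2^{2^{O((\log^* m)^2)}}$, which grows more slowly than every iterated logarithm. The algorithm is a loop-erased random walk with adaptive probabilities. It is also constant-competitive against every offline strategy that uses slightly smaller buckets.

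As a special case, a fully dynamic graph of constant arboricity $\alpha$ can be oriented in this time with out-degree $\alpha+1$. Out-degree $\alpha$ is known to require linear time.
\end{abstract}

\section{Introduction}

\paragraph{Cuckoo Hashing Basics.}
A cuckoo hash table has $n$ buckets of $\ell$ slots each. A key $x$ must be stored in one of the buckets $h_1(x),\dots,h_k(x)$, so a lookup reads only $k$ buckets \cite{PR,FPSS,DW}. An assignment of keys to distinct slots that obeys this rule is a \emph{placement}. For $k=2$ the keys are the edges of a multigraph, and a placement amounts to an orientation with out-degree at most $\ell$.

We say that a set of keys has \emph{slack $\eps$} if, for every $j$, any $j$ buckets contain all hash values of at most $(1-\eps)\ell j$ keys. By Hall's theorem, a placement exists if and only if the keys have slack $0$. For random hash functions, $k\ge3$ and $\ell=1$, every load below the load threshold gives constant slack with high probability \cite{FPS}.

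\paragraph{Cuckoo Insertions.}
An insertion may have to move other keys. Walzer \cite{Walzer} proved that random walk insertion takes constant expected amortised time below the peeling threshold. He named three further goals: deletions, larger buckets, and all loads up to the load threshold. Bell and Frieze \cite{BellFrieze} reached the last of these. Both analyses need random hash values.

This leaves a more basic question: \emph{is slack alone enough to make updates cheap?} Without slack, updates can take linear time \cite{BF}. With constant slack, augmenting paths of logarithmic length exist, but it is not evident how to find them quickly or how to do better on average.

\paragraph{Contribution.}
We show that any positive slack is enough, for all $k$ and $\ell$ and with deletions. Let $\OPT_\eps$ be the least cost of an offline strategy that may split keys between their buckets but may only use capacity $(1-\eps)\ell$ in each bucket. The cost is the number of insertions plus the total movement (see Section~\ref{sec:alg}). We write $[a]=\{1,\dots,a\}$, and $\log$ is binary.

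\begin{theorem}\label{thm:main}
Let $k\ge2$, $\ell\ge1$ and $1/\eps\ge3$ be integers. There is a randomised online algorithm for maintaining a placement with the following properties. Fix any hash functions and any update sequence that starts from the empty table, contains $N$ insertions and never has more than $m\ge2$ keys present.
\begin{enumerate}
\item If the keys have slack $2\eps$ at all times, then the expected total time is at most
\[ N\cdot\min\Big\{O\big(k^3\eps^{-6}\log(1/\eps)\log m\big),\ 2^{2^{O(k(\log^*m)^2/\eps)}}\Big\}. \]
\item Whenever $\OPT_\eps$ is finite, the expected total time is $O(k^3\eps^{-5}\log(1/\eps))\cdot\OPT_\eps$.
\end{enumerate}
\end{theorem}

All hidden constants are absolute, and the bounds cover the number of moved keys as well. Hash values take constant time to evaluate, a deletion comes with the position of its key, and setting up the empty table is not counted.

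\begin{corollary}\label{cor}
The following expected amortised update times hold for every fixed update sequence.
\begin{enumerate}
\item An $n$-vertex graph whose arboricity stays at most a given $\alpha$ can be oriented with out-degree $\alpha+1$ in time $O(\alpha^6\log(2\alpha)\log n)$. For constant $\alpha$ the time is $2^{2^{O((\log^*n)^2)}}$. The latter bound also holds for out-degree $\lceil(1+\eps)\alpha\rceil$, with any $\alpha$ and constant $\eps>0$.
\item Let $k,\eps,b$ be constants. Cut the sequence into epochs of $\lceil m/b\rceil$ insertions. If, for each epoch, the set of all keys present at some point in it has slack $\eps$, then the time is $O(1)$.
\end{enumerate}
\end{corollary}

These guarantees have a price. The algorithm is not the plain random walk, and it uses $O(n+km)$ auxiliary words, which lookups never read. Against an adversary who sees the placement we lose a factor of $\log m$. The second bound in Theorem~\ref{thm:main}(i) is of asymptotic interest only, but its large parameters occur only in the analysis.

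\paragraph{Related Work and Comparison.}
Table~\ref{tab} lists the closest results.

\begin{table}[h]
\centering\small
\begin{tabular}{llllll}
\toprule
 & hashing & parameters & room needed & deletions & time\\
\midrule
\cite{Walzer} & random & $k\ge3$, $\ell=1$ & below peeling threshold & no & $O(1)$\\
\cite{BellFrieze} & random & $k\ge3$, $\ell=1$ & below load threshold & limited & $O(1)$\\
\cite{BF} & arbitrary & $k=2$ & $\ell=O(\alpha)$ & yes & $O(\log n)$\\
\cite{HW,LogLog,Iter} & arbitrary & $k=2$ & $\ell=O(\alpha)$ & yes & down to iterated log\\
\cite{CHRT} & arbitrary & $k=2$ & $\ell=\alpha+1$ & yes & $\tilde O(n^{5/7})$\\
\textbf{new} & arbitrary & all $k,\ell$ & any constant slack & yes & $2^{2^{O((\log^*m)^2)}}$\\
\bottomrule
\end{tabular}
\caption{Update times for constant $k$ and constant arboricity $\alpha$.}\label{tab}
\end{table}

\begin{description}[itemsep=2pt]
\item[\cite{Walzer,BellFrieze}] analyse the plain random walk, which needs no auxiliary memory. Our theorem does not subsume them.
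\item[\cite{BF}] shows, for graphs, that a simple deterministic algorithm is competitive against offline strategies with about half the out-degree. Theorem~\ref{thm:main}(ii) uses randomisation to replace this factor of two by $1+\eps$, and it holds for all $k$.
\item[\cite{HW,LogLog,Iter}] recently broke the logarithmic barrier for out-degree $O(\alpha)$, reaching $O(\log\log n)$ and then iterated logarithmic time. We claim no improvement in that regime. What is new here is that arbitrarily small slack suffices, also for hypergraphs and for buckets with a single slot.
\item[\cite{CHRT}] gives the best bound we know of for out-degree $\alpha+1$. Polylogarithmic time is known for out-degree $\alpha+2$ \cite{CR}.
\item[\cite{BKKPS}] turns static guarantees for a hash family into dynamic ones by enlarging the buckets, and asks whether this can be done at load factors close to $1$. Corollary~\ref{cor}(ii) does so for families whose static guarantee includes slack. Our bound is amortised, whereas \cite{BKKPS} also bounds individual operations.
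\item[\cite{BBLS}] gives competitive algorithms with $1+\eps$ augmentation for general \emph{fractional} packing and covering problems. Our fractional step is a simple and fast special case with a worse ratio.
\end{description}

\paragraph{Technical Overview.}
The proof has three parts.

The first is a rounding method. Suppose each key has a distribution on slots, and the total probability on every slot is at most $1-\gamma$. We insert a key with the loop-erased walk that Goel, Kapralov and Khanna \cite{GKK} use for regular bipartite graphs. From an unfavourable placement this walk needs logarithmically many steps. We show that no fixed update sequence can produce such placements often. The reason is that shifting keys along the walk is reversible for a weight on placements that involves a determinant.

The second part supplies these distributions. An overloaded bucket pushes a little probability away from itself. This is online gradient descent \cite{Zinkevich}, and can be seen as a fractional form of the reset rule of \cite{BF}.

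The third and longest part bounds $\OPT_\eps$. By duality, we may suppose that each bucket emits points in time. In the key-centred spirit of \cite{Walzer}, we count for each key the \emph{rounds} in which all its buckets emit a point. Slack constrains only what happens at a single time, while the points of a round may lie far apart. We therefore spread each bucket's points over time, adding almost no mass, so that interleaved point sets overlap almost completely.

\paragraph{Outline.}
Section~\ref{sec:alg} describes the algorithm and reduces Theorem~\ref{thm:main} to two propositions. The first, on walks, is proved in Section~\ref{sec:walk}. The second, on $\OPT_\eps$, is reduced in Section~\ref{sec:rounds} to a smoothing statement, which we prove in Section~\ref{sec:smooth}.

\section{Fractional Placements and Loop-Erased Walks}\label{sec:alg}

\paragraph{Offline Strategies.}
A reinserted key is regarded as a new key. The pair $(x,i)$ is an \emph{option} at bucket $h_i(x)$. A \emph{fractional placement} gives each key a probability vector $y_x$ on $[k]$. The \emph{load} of a bucket is the sum of $y_x(i)$ over its options. By max-flow min-cut, slack $\eps$ is equivalent to the existence of a fractional placement with loads at most $(1-\eps)\ell$.

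An offline strategy chooses such a placement $y^t$ for the keys present just after the $t$-th insertion, for each $t\in[N]$. Its \emph{movement} is $\sum_t\sum_x\|y^t_x-y^{t-1}_x\|_1$, where $x$ ranges over the keys present at both times. We define $\OPT_\eps$ as $N$ plus the least possible movement.

\paragraph{The Walk.}
Suppose each key $x$ has a distribution $\pi_x$ on the slots of its buckets. The procedure \textsc{Walk}$(x)$ stores $x$ as follows.
\begin{enumerate}[label=\arabic*.]
\item Draw a slot $s_0$ from $\pi_x$. While $s_t$ holds a key $x'$, draw $s_{t+1}$ from $\pi_{x'}$. We call each such draw a \emph{step}. Nothing is moved yet.
\item Let $u_0=s_0$, and let $u_{i+1}$ be the slot drawn right after the last visit to $u_i$. This gives a path $u_0,\dots,u_p$ of distinct slots that ends in a free slot.
\item For $i=p-1,\dots,0$, move the key in $u_i$ to $u_{i+1}$. Store $x$ in $u_0$.
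\end{enumerate}
A deletion just frees a slot.

\begin{proposition}\label{prop:walk}
Let $0<\gamma<1$. Fix a sequence of updates with $N'$ insertions, including the distributions $\pi_x$, such that $\sum_{x\text{ present}}\pi_x(s)\le1-\gamma$ for all slots $s$ at all times. The total number $W$ of steps satisfies
\[ \E\big[(1+\gamma/2)^W\big]\le(2/\gamma)^{2N'}. \]
In particular, $\E[W]=O(N'\gamma^{-1}\log(2/\gamma))$.
\end{proposition}

\paragraph{The Full Algorithm.}
Let $\theta=\eps/(4k)$ and $\eta=\eps\theta/2$. Each key has a probability vector $w_x$ on $[k]$. An option $(x,i)$ is \emph{active} if $w_x(i)\ge\theta$. The \emph{pressure} of a bucket is the sum of $w_x(i)$ over its active options. To \emph{push} an active option $(x,i)$ is to subtract $\eta$ from $w_x(i)$ and then add $\eta/k$ to every entry of $w_x$.

The distribution $\pi_x$ picks an active option with probability proportional to $w_x(i)$, and then a uniformly random slot of that bucket. A key $x$ is inserted as follows.
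\begin{enumerate}[label=\arabic*.]
\item Let $w_x$ be uniform.
\item While some bucket has pressure above $(1-\eps/2)\ell$, push all active options at that bucket simultaneously.
\item Take every key whose options were pushed out of the table. Then call \textsc{Walk} for each of these keys and for $x$, using the updated distributions.
\end{enumerate}

\begin{lemma}\label{lem:push}
There are at most $2\OPT_\eps/\eta^2$ pushes in total.
\end{lemma}

\begin{proof}
Let $y$ be the current placement of an optimal offline strategy, and let $\Phi=\frac12\sum_x\|w_x-y_x\|_2^2$. A new key raises $\Phi$ by at most $1$, a deletion does not raise it, and a change of $y$ raises it by at most its $\ell_1$-norm. So $\Phi$ rises by at most $\OPT_\eps$ in total.

Pushing a set $I$ of options of $x$ subtracts $\eta d$ from $w_x$, where $d=\one_I-\frac{|I|}{k}\one$ and $\|d\|_2^2\le|I|$. The entries of $w_x-y_x$ sum to zero, so $\Phi$ changes by at most $-\eta\sum_{i\in I}(w_x(i)-y_x(i))+|I|\eta^2/2$.

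Now consider a bucket with $a$ active options and pressure $\Pi>(1-\eps/2)\ell$. Its load under $y$ is at most $(1-\eps)\ell\le(1-\eps/2)\Pi$, and $\Pi\ge a\theta$. Pushing its options therefore changes $\Phi$ by at most
\[ -\eta\eps\Pi/2+a\eta^2/2\le-a\eta^2/2. \]
The claim follows because $\Phi$ starts at $0$ and is never negative.
\end{proof}

\begin{proposition}\label{prop:opt}
If the keys have slack $2\eps$ at all times, then
\[ \OPT_\eps\le N\cdot\min\Big\{O(\eps^{-1}\log m),\ 2^{2^{O(k(\log^*m)^2/\eps)}}\Big\}. \]
\end{proposition}

Before proving the two propositions, we derive the main results from them.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The inactive options of a key have total weight at most $\eps/4$. So at the end of line 2 of an insertion, every slot has $\sum_x\pi_x(s)\le(1-\eps/2)/(1-\eps/4)\le1-\eps/4$. The same holds throughout line 3, where only some of the keys are in the table.

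The vectors $w_x$ evolve deterministically. Hence the calls to \textsc{Walk} and the removals form a fixed sequence, in which a key with a changed distribution counts as new. Proposition~\ref{prop:walk} applies with $\gamma=\eps/4$ and, by Lemma~\ref{lem:push}, with $N'=O(k^2\eps^{-4}\OPT_\eps)$.

All weights are integer multiples of $\eta/k$. Each bucket stores its pressure and a list of its active options, and we keep a list of the buckets whose pressure is too high. A push then takes time $O(k)$, and a draw takes expected time $O(k)$. Loops are erased by recording with each visited key the last slot drawn for it. This proves (ii), and (i) follows from Proposition~\ref{prop:opt}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
For (i), let $k=2$ and $m=n^2$. A graph of arboricity $\alpha$ has slack $1-\alpha/\ell$, so Theorem~\ref{thm:main}(i) applies. For (ii), use one fractional placement throughout each epoch. Changing epochs causes movement at most $2m$, so $\OPT_\eps\le(1+2b)N$.
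\end{proof}

\section{Bounding the Number of Steps using Determinants}\label{sec:walk}

Let $z=1+\gamma/2$ and $\beta=\gamma/2$. For a placement $M$, let $A_M$ be the matrix indexed by slots whose row $s$ is $z\pi_x$ if $s$ holds the key $x$, and zero if $s$ is free. Its column sums are at most $z(1-\gamma)\le1-\beta$. The \emph{weight} of a walk on the slots is the product of the entries of $A_M$ along it. For a walk in line 1 of \textsc{Walk}, this is its probability given $s_0$, multiplied by $z$ for each step.

\paragraph{Determinants.}
For a set $U$ of slots, let $\Delta(M,U)$ be the determinant of $I-A_M$ with the rows and columns in $U$ removed, and let $\Delta(M)=\Delta(M,\emptyset)$. These numbers are positive, as the spectral radius of $A_M$ is below $1$. Note that $\Delta(M,U)$ depends only on the contents of the slots outside $U$. By Cramer's rule and the Neumann series, for $s\notin U$,
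\begin{equation}\label{eq:cramer}
\frac{\Delta(M,U\cup\{s\})}{\Delta(M,U)}=\text{total weight of the walks from $s$ to $s$ that avoid $U$}\ \in[1,1/\beta].
\end{equation}
If $s$ is free, then the ratio is $1$. Write $M+(x,s)$ for $M$ with $x$ added in the free slot $s$. Since $\Delta(M)=\Delta(M+(x,s),\{s\})$, we get
\begin{equation}\label{eq:add}
\beta\,\Delta(M)\le\Delta(M+(x,s))\le\Delta(M).
\end{equation}
We define
\[ \wt(M)=\Delta(M)\prod_x\pi_x(M(x)). \]

\paragraph{Reversibility.}
Let $P=(u_0,\dots,u_p)$ be a path of distinct slots of which only $u_p$ is free. Let $g_M(P)$ be the total weight of the walks whose loop erasure is $P$. Such a walk splits uniquely into the steps of $P$ and, for each $i$, a closed walk at $u_i$ that avoids $u_0,\dots,u_{i-1}$. Telescoping \eqref{eq:cramer} gives the classical formula for loop-erased walks (see \cite[Chapter~9]{LL}):
\begin{equation}\label{eq:lerw}
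g_M(P)=\frac{\Delta(M,P)}{\Delta(M)}\prod_{i<p}A_M[u_i,u_{i+1}].
\end{equation}

\begin{lemma}\label{lem:rev}
Let $\tilde M$ arise from $M$ by shifting the keys along $P$, which frees $u_0$. Let $\tilde P$ be the reverse of $P$. Then $\wt(M)\,g_M(P)=\wt(\tilde M)\,g_{\tilde M}(\tilde P)$.
\end{lemma}

\begin{proof}
Let $x_i$ be the key in $u_i$ under $M$. We have $\Delta(M,P)=\Delta(\tilde M,P)$. By \eqref{eq:lerw}, both sides equal
\[ z^p\,\Delta(M,P)\prod_{i<p}\pi_{x_i}(u_i)\,\pi_{x_i}(u_{i+1})\prod_{x\notin\{x_0,\dots,x_{p-1}\}}\pi_x(M(x)).\qedhere \]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:walk}]
Every walk ends almost surely, because the spectral radius of $A_M$ is below $1$. At a given point of the sequence, let $W'$ be the number of steps so far, and put
\[ \mu(M)=\E\big[z^{W'}\cdot\one[\text{the current placement is }M]\big]. \]
We show that after $j$ insertions $\mu\le K\cdot\wt$, where $K=\beta^{-2j}$. This holds for the empty table. In the induction step, $\mu'$ denotes the function after the update.

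If $x$ is deleted, then by \eqref{eq:add},
\[ \mu'(M)=\sum_{s\text{ free}}\mu(M+(x,s))\le K\,\wt(M)\sum_s\pi_x(s)=K\,\wt(M). \]

If $x$ is inserted, consider an outcome $\tilde M+(x,s)$. It arises from the pairs $(M,P)$ for which $P$ starts in $s$ and shifting along $P$ gives $\tilde M$. Such a pair is determined by $\tilde P$, which ends in $s$. By Lemma~\ref{lem:rev},
\[ \mu'(\tilde M+(x,s))=\pi_x(s)\sum_{(M,P)}\mu(M)\,g_M(P)\le K\,\pi_x(s)\,\wt(\tilde M)\sum_{\tilde P}g_{\tilde M}(\tilde P). \]
The last sum is at most the total weight of all walks that end in $s$. This is a column sum of $\sum_{t\ge0}A_{\tilde M}^t$, hence at most $1/\beta$. Moreover, $\pi_x(s)\wt(\tilde M)\le\wt(\tilde M+(x,s))/\beta$ by \eqref{eq:add}. So $K$ grows by a factor of $\beta^{-2}$, as claimed.

At the end, delete all remaining keys. The empty placement has weight $1$, so $\E[z^W]\le\beta^{-2N'}$. Jensen's inequality gives the bound on $\E[W]$.
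\end{proof}

\paragraph{Adaptive Adversaries.}
From any placement, the walk is at a given slot after $t$ steps with probability at most $(1-\gamma)^t$, again by the bound on column sums. So it takes more than $t$ steps with probability at most $m(1-\gamma)^t$, and $O(\gamma^{-1}\log m)$ steps in expectation. Lemma~\ref{lem:push} and Proposition~\ref{prop:opt} hold for every sequence. Theorem~\ref{thm:main}(i) therefore holds against adaptive adversaries with an additional factor of $O(\log m)$.

\section{Bounding the Offline Cost using Rounds}\label{sec:rounds}

\paragraph{Tracks.}
A \emph{track} is a nondecreasing sequence $p=(p_1,\dots,p_{|p|})$ in $[T]$. We put $p_j=1$ for $j<1$ and $p_j=T$ for $j>|p|$. The track $p$ \emph{dominates} a track $\tau=(\tau_1,\dots,\tau_r)$ if there are indices $1\le F(1)<\dots<F(r)\le|p|$ with
\begin{equation}\label{eq:dom}
p_{F(i)}\le\tau_i\le p_{F(i)+1}\qquad\text{for all }i\in[r].
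\end{equation}
For a measure $\nu$ on $[T]$, we write $\|\nu\|$ for its total mass.

\begin{proposition}\label{prop:smooth}
Let $T\ge2$ and $0<\delta<1$. There are a number $f=2^{2^{O((\log^*T)^2/\delta)}}$ and, for all tracks $p$ and $\tau$, measures $\rho_p$ and $\nu_\tau$ on $[T]$ such that, with $r=|\tau|$:
\begin{enumerate}
\item $\|\rho_p\|\le(1+\delta)|p|$.
\item $\nu_\tau$ is supported on $[\tau_1,\tau_r]$, and $\|\nu_\tau\|\ge r-f$.
\item If $p$ dominates $\tau$, then $\|(\nu_\tau-\rho_p)_+\|\le3\delta r+f$.
\end{enumerate}
\end{proposition}

It is essential that $\rho_p$ depends on $p$ alone and that the factor in (i) is close to $1$. We postpone the proof and first show how this bounds $\OPT_\eps$.

\begin{proof}[Proof of Proposition~\ref{prop:opt}]
\emph{The logarithmic bound} follows from the usual expansion argument (compare \cite{BF,FPSS}). Split each key into $q=\lceil2/\eps\rceil$ tokens. Give each bucket room for $\lfloor(1-\eps)\ell q\rfloor\ge(1-3\eps/2)\ell q$ tokens, and insert tokens along shortest augmenting paths.

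Suppose the set $B_i$ of buckets reachable by at most $i$ evictions is full. The tokens in $B_i$ have all their hash values in $B_{i+1}$. Slack $2\eps$ then gives $|B_{i+1}|\ge(1+\eps/2)|B_i|$. At most $4m$ buckets can be full, so the paths have length $O(\eps^{-1}\log m)$. Moving one token causes movement $2/q$.

\emph{For the second bound}, cut the sequence into epochs of $m$ insertions. Joining strategies for consecutive epochs causes movement at most $2N$ in total. The epochs together involve at most $2N$ keys, counted with multiplicity. So consider one epoch, with key set $X$ and times $1,\dots,T\le m$. We may assume $T\ge2$. Let $f$ be given by Proposition~\ref{prop:smooth} with $\delta=\eps/(15k)$. It suffices to achieve movement $O(kf|X|/\eps)$.

Minimising the movement is a feasible linear program. We dualise its capacity constraints, using prices $P_v(t)\ge0$ with sum $\|P\|$. The least movement then equals
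\begin{equation}\label{eq:dual}
\max_P\ \Big(\sum_{x\in X}\mathrm{cost}_x(P)-(1-\eps)\ell\,\|P\|\Big).
\end{equation}
Here $\mathrm{cost}_x(P)$ is the minimum, over all sequences $(y_x^t)$, of the movement of $x$ plus the price $\sum_t\sum_iy_x^t(i)P_{h_i(x)}(t)$.

Fix $P$ and let $\lambda=10/\eps$. Regard time $t$ as the real interval $(t-1,t]$, during which bucket $v$ accrues price at rate $P_v(t)$. Let $v$ emit a \emph{point} whenever its accrued price reaches a new positive multiple of $\lambda$. There are at most $\|P\|/\lambda$ points in all.

Cut the lifetime of $x$ into \emph{rounds}, where a round ends as soon as every bucket of $x$ has emitted a point in it. Let $r_x$ be the number of complete rounds. In each round, including a final incomplete one, some bucket of $x$ emits no point before the round's end. By staying in that bucket, $x$ pays at most $\lambda$. Average this strategy over each interval $(t-1,t]$. The price paid is unchanged, and the movement is at most $2r_x$. Hence
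\begin{equation}\label{eq:cost}
\mathrm{cost}_x(P)\le(\lambda+2)(r_x+1).
\end{equation}

Rounding real times up turns the points of $v$ into a track $p^v$, and the ends of the complete rounds of $x$ into a track $\tau^x$. For each bucket $v$ of $x$, the track $p^v$ dominates $\tau^x$: let $F(i)$ count the points of $v$ up to the end of round $i$. Write $\rho_v=\rho_{p^v}$ and $\nu=\nu_{\tau^x}$. Parts (ii) and (iii) of Proposition~\ref{prop:smooth} give
\[ \sum_{t:\,x\text{ present}}\ \min_i\rho_{h_i(x)}(t)\ \ge\ \|\nu\|-\sum_{i}\|(\nu-\rho_{h_i(x)})_+\|\ \ge\ (1-3k\delta)r_x-(k+1)f. \]
At each time $t$ there is a fractional placement with loads at most $(1-2\eps)\ell$. A minimum is at most a weighted average, so
\[ \sum_{x\text{ present}}\min_i\rho_{h_i(x)}(t)\le(1-2\eps)\ell\sum_v\rho_v(t). \]
Summing the first inequality over $x$ and the second over $t$, and using part (i), we obtain
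\[ (1-3k\delta)\sum_xr_x\le(1+\delta)(1-2\eps)\ell\,\|P\|/\lambda+(k+1)f|X|. \]
Our constants satisfy $(1+2/\lambda)(1+\delta)/(1-3k\delta)\le1+\eps$. So when we insert this bound and \eqref{eq:cost} into \eqref{eq:dual}, the coefficient of $\|P\|$ is at most $((1+\eps)(1-2\eps)-(1-\eps))\ell\le0$. What remains is $O(kf|X|/\eps)$.
\end{proof}

\section{Smoothing Tracks}\label{sec:smooth}

It remains to prove Proposition~\ref{prop:smooth}. Each point of a track sends its unit of mass to times that are computed from a tuple of later points at geometrically growing distances. Where $p$ is at most moderately denser than $\tau$, the two tracks choose almost the same times. Where $p$ is much denser, it can afford a little extra mass on every time that $\tau$ might choose.

\subsection{Marking a tuple of times}

The next lemma is a deterministic variant of the \textsc{TreeLog} recursion, which comes from differentially private learning \cite{KLMNS,CLNSS}.

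\begin{lemma}\label{lem:mark}
There is an integer $\kappa$ with $\log^*T\le\kappa\le\log^*T+O(1)$ such that the following holds for $L=\kappa2^{\kappa+3}+1$. Each sorted tuple $q\in[T]^L$ has a value $\mk(q)\in[q_1,q_L]$, and each nonempty $S\subseteq[T]$ has a set $\lst(S)\subseteq[T]$ of size at most $3(3|S|)^\kappa$, with this property. If
\[ t_0\le q_1\le t_1\le\dots\le q_L\le t_L \]
and $S$ meets all but at most $2^\kappa$ of the intervals $[t_{i-1},t_i]$, then $\mk(q)\in\lst(S)$.
\end{lemma}

\begin{proof}
Let $T_\kappa=T$ and $T_{j-1}=\lceil\log(T_j+1)\rceil$, where $\kappa\ge\log^*T$ is least with $T_0\le2$. Let $\sigma=2^{\kappa+2}$. We say that $S$ \emph{$j$-hits} a multiset $Q$ if $S$ meets every union of at most $2^j$ intervals that contains at least $\sigma$ elements of $Q$.

We use induction on $j$. On the domain $\{0,\dots,T_j\}$, we define $\mk_j(Q)\in[\min Q,\max Q]$ for all $Q$ with $|Q|>2j\sigma$, and sets $\lst_j(S)$ of size at most $3(3|S|)^j$. These will satisfy $\mk_j(Q)\in\lst_j(S)$ whenever $S$ $j$-hits $Q$. For $j=0$, take $\min Q$ and the whole domain.

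Let $j\ge1$. For integers $c,t$, let $\mathrm{lev}_c(t)$ be the least $a$ such that $c$ and $t$ lie in a common dyadic interval of size $2^a$. Let $\lst_j(S)$ consist of $S$ and, for all $c\in S$ and all positive $a\in\lst_{j-1}(\mathrm{lev}_c(S))$, the first and last integer of the dyadic interval of size $2^{a-1}$ around $c$. This set has the required size.

Given $Q$, fix a minimal dyadic interval $I$ that contains at least $\sigma$ elements of $Q$. If $I$ is a single point, let this point be the mark. It lies in every $S$ that $j$-hits $Q$.

Otherwise $I$ contains fewer than $2\sigma$ elements. Let $Q'$ be the multiset of values $\mathrm{lev}_c(t)$ for the elements $t$ of $Q$ outside $I$. It is the same for all $c\in I$. Let $a=\mk_{j-1}(Q')$, so that $a>\log|I|$. The dyadic interval of size $2^{a-1}$ around $I$ contains some but not all elements of $Q$. Hence its first or its last integer lies in $[\min Q,\max Q]$, and we take such an integer as $\mk_j(Q)$.

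If $S$ $j$-hits $Q$, then it contains some $c\in I$. The preimage of an interval under $\mathrm{lev}_c$ is a union of at most two intervals. So $\mathrm{lev}_c(S)$ $(j-1)$-hits $Q'$, and therefore $\mk_j(Q)\in\lst_j(S)$. This completes the induction.

Now take $j=\kappa$, and intersect the lists with $[T]$. An interval that contains $b$ of the $q_i$ contains at least $b-2$ of the intervals $[t_{i-1},t_i]$. So a union of at most $2^\kappa$ intervals that contains $\sigma$ of the $q_i$ contains at least $2^{\kappa+1}$ of them, and $S$ meets one of these. Thus $S$ $\kappa$-hits $q$.
\end{proof}

Taking $S=\{t_0,\dots,t_L\}$ shows that, for fixed $t_0,\dots,t_L$, the mark takes at most $\Gamma:=3(3L+3)^\kappa$ values.

\subsection{The measures}

\paragraph{Parameters.}
For a large absolute constant $C$, let
\begin{align*}
s&=\lceil(2+2\ln\Gamma)/\delta\rceil, & u_0&=\lceil C\kappa^3/\delta\rceil, & u_j&=\lceil2^{u_{j-1}/(4\kappa)}\rceil,\\
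J&=\lceil18\kappa/\delta\rceil, & R_j&=2^{u_j}, & g_l&=2s(u_0+1)(L+2)^{l-1},\\
H&=\lceil24\kappa(L+1)g_J/\delta\rceil, & R&=2R_0, & Z&=2^{2H}.
\end{align*}
We have $\log H=O(\kappa^2/\delta+\log u_0)$. So we can fix $C$ such that $2H\le u_1$. Then $f:=37\kappa Z$ has the claimed size.

Let $K$ be least with $u_K\ge2\log T$. For large $C$ we have $u_j\ge2^{\sqrt{u_{j-1}}}$ and hence $u_{j+2}\ge2^{u_j}$. This gives $K\le2\kappa$.

\paragraph{Random Scales.}
Choose $g\in\{g_1,\dots,g_J\}$ and $c\in\{0,\dots,H-1\}$ independently and uniformly, and put $d_i=2^{c+gi}$. Note that $d_i/d_{i-1}\ge R^{2s}$ and $d_{L+1}\le Z/2$.

For a track $p$, an index $a$ and $0\le j\le s$, let $C_j(p,a)$ be the set of values $\mk(q)$ over all tuples with
\[ p_{a+d_iR^{-s-j}}\le q_i\le p_{a+d_iR^{-s+j}}\qquad\text{for }i\in[L]. \]
These sets are nonempty and grow with $j$. All tuples involved have $q_i\in[p_{a+d_{i-1}},p_{a+d_i}]$, so $|C_s(p,a)|\le\Gamma$. Let $\mix(p,a)$ be the average, over $j\in[s]$, of the uniform distribution on $C_j(p,a)$.

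\begin{lemma}\label{lem:stable}
If $p_{a+x}\le\tau_{\xi+x}\le p_{a+Rx}$ for all $x\in[d_L]$, then $\|(\mix(\tau,\xi)-\mix(p,a))_+\|\le\delta$.
\end{lemma}

\begin{proof}
Write $C_j=C_j(\tau,\xi)$ and $C'_j=C_j(p,a)$. The hypothesis gives $C_j\subseteq C'_{j+1}\subseteq C_{j+2}$ for $j\le s-2$. So the uniform distributions on $C_j$ and $C'_{j+1}$ have common mass at least $|C_j|/|C_{j+2}|\ge1-\ln(|C_{j+2}|/|C_j|)$. Summing over $j\in[s-2]$ shows that the two mixtures have common mass at least $(s-2-2\ln\Gamma)/s\ge1-\delta$.
\end{proof}

\paragraph{Extra Mass.}
For an index $a$ of $p$ and $j\in[K]$, let
\[ S_j(a)=\{p_{a\pm2^u}:0\le u\le u_j+2H\}\qquad\text{and}\qquad\Lambda_j(a)=\lst(S_j(a)). \]
Let $\Lambda_{K+1}(a)=[T]$. For $j\in[K]$ we have $|S_j(a)|\le6u_j$, and so
\[ |\Lambda_j(a)|\le3(18u_j)^\kappa\le3\cdot36^\kappa\,2^{u_{j-1}/4}\le\sqrt{R_{j-1}}. \]
The final bound also holds for $j=K+1$, by the choice of $K$. We can now define
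\[ \rho_p=\sum_{a=1}^{|p|}\Big(\E_{g,c}[\mix(p,a)]+\sum_{j=1}^{K+1}\frac{4}{R_{j-1}}\one_{\Lambda_j(a)}\Big),\qquad \nu_\tau=\sum_{Z<\xi\le r-Z}\E_{g,c}[\mix(\tau,\xi)]. \]
Part (i) of Proposition~\ref{prop:smooth} holds because $\sum_{j\ge0}4/\sqrt{R_j}\le\delta$ for large $C$. Part (ii) is immediate.

\subsection{The shape of a dominating track around a random index}

Fix a track $p$ that dominates $\tau$, with $F$ as in \eqref{eq:dom}. Extend $F$ to all integers, with increments of $1$ outside $[r]$. For an integer interval $I=(i,i']$, write $F(I)=F(i')-F(i)\ge|I|$.

Choose $\xi\in[r]$ uniformly and independently of $g$ and $c$, and let $\xi_i=\xi+d_i$. For $i\in[L]$ we call $I_i=(\xi_{i-1},\xi_i]$ a \emph{rung}. It
\begin{itemize}[itemsep=1pt]
\item \emph{rises} if $F(I_i)\ge F((\xi-d_0,\xi_{i-1}])$, and
\item \emph{falls} if $F(I_i)>F((\xi_i,\xi_L+d_0])$.
\end{itemize}
The \emph{class} $\cl(y,d)$ is the least $j\le K$ such that $F(I)\le R_j|I|$ for all integer intervals $I\ni y$ with $|I|\le d$. If there is no such $j$, the class is $K+1$. We call $y$ \emph{steady} if $\cl(y,d_0)=\cl(y,d_{L+1})$, and then write $\cl(y)$ for this value.

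\begin{lemma}\label{lem:shape}
With probability at least $1-2\delta-f/r$, both $\xi$ and $\xi_L$ are steady and one of the following holds.
\begin{enumerate}[label=(\alph*)]
\item Fewer than $2^\kappa$ rungs fail to rise.
\item Fewer than $2^\kappa$ rungs fail to fall, and $\cl(\xi_L)\ge1$.
\end{enumerate}
\end{lemma}

\begin{proof}
For fixed $g$ and $c$, shifting $\xi$ by at most $Z$ changes any probability by at most $Z/r$. For fixed $y$, the class $\cl(y,2^c)$ is nondecreasing in $c$ and increases at most $K+1$ times. So $\xi$ or $\xi_L$ fails to be steady with probability at most
\begin{equation}\label{eq:steady}
2(K+1)(L+1)g_J/H+Z/r.
\end{equation}

Let $B(y;a,b)$ be the event $F((y-a,y])>F((y,y+b])$. For $0\le i\le L$ define
\[ \weak_i=B(\xi_i;2d_i,d_{i+1}/2)\qquad\text{and}\qquad\strong_i=B(\xi_i;d_0,d_{L+1}). \]
For $i\le j$, the left interval of $\weak_j$ contains that of $\strong_i$, and the right interval of $\weak_j$ is contained in that of $\strong_i$. Hence $\strong_i$ implies $\weak_j$.

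We claim that these events nearly coincide. Let $\varphi(e)=\Pr[B(\xi;2^c,2^{c+e})]$, which is nonincreasing in $e$. Condition on $g=g_l$. Shifting $\xi$ and then $c$ gives
\[ \Pr[\weak_j]\le\varphi(g_l-2)+Z/r+(L+1)g_J/H. \]
Since $(L+1)g_l\le g_{l+1}-2$, shifting $\xi$ also gives $\Pr[\strong_i]\ge\varphi(g_{l+1}-2)-Z/r$. On averaging over $l$, the differences of $\varphi$ telescope. Thus, for all $i\le j$,
\[ \Pr[\weak_j\setminus\strong_i]\le\psi:=1/J+(L+1)g_J/H+2Z/r. \]
Let $Y$ count how many of the following $2L$ events occur: $\weak_i\setminus\strong_i$ for $0\le i<L$, and $\weak_L\setminus\strong_i$ for $i\in[L]$. Since $L\le9\kappa2^\kappa$, Markov's inequality gives $\Pr[Y\ge2^\kappa]\le18\kappa\psi$. The sum of this bound and \eqref{eq:steady} is at most $2\delta+f/r$.

Now assume that $\xi$ and $\xi_L$ are steady and that $Y<2^\kappa$.

If $\weak_L$ fails, then no $\strong_i$ holds, so fewer than $2^\kappa$ of the events $\weak_i$ hold. Whenever $\weak_{i-1}$ fails, rung $i$ rises. This gives (a).

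If $\weak_L$ holds, then fewer than $2^\kappa$ of the events $\strong_i$ with $i\in[L]$ fail. Whenever $\strong_i$ holds, rung $i$ falls. Moreover, $\weak_L$ implies $F((\xi_L-2d_L,\xi_L])>d_{L+1}/2\ge R_0\cdot2d_L$, so $\cl(\xi_L)\ge1$. This gives (b).
\end{proof}

\subsection{Putting the pieces together}

\begin{proof}[Proof of Proposition~\ref{prop:smooth}(iii)]
By Lemma~\ref{lem:shape}, the triples $(\xi,g,c)$ that violate its conclusion contribute mass at most $2\delta r+f$ to $\nu_\tau$. We discard them. Now fix $g$ and $c$, and consider the remaining indices $\xi$ with $Z<\xi\le r-Z$.

\emph{Indices of class $0$.} Let $a=F(\xi)$. For $x\in[d_L]$ we have
\[ x\le F(\xi+x)-a\le F((\xi-1,\xi+x])-1\le R_0(x+1)-1\le Rx-1. \]
With \eqref{eq:dom} this yields $p_{a+x}\le\tau_{\xi+x}\le p_{a+Rx}$, so Lemma~\ref{lem:stable} applies. The indices $F(\xi)$ are distinct. Hence the sum of these measures $\mix(\tau,\xi)$ exceeds $\sum_a\mix(p,a)$ by a total mass of at most $\delta r$.

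\emph{All other indices.} Assign one of the cases (a) and (b) that holds to each such $\xi$. Define its \emph{centre} to be $y=\xi$ in case (a) and $y=\xi_L$ in case (b). In both cases $j:=\cl(y)\ge1$. We claim that
\begin{equation}\label{eq:cover}
\mix(\tau,\xi)\le\one_{\Lambda_j(a)}\qquad\text{whenever }F(y-d_0)<a\le F(y+d_0).
\end{equation}
This is trivial for $j=K+1$, so let $j\le K$. The interval $(\xi-d_0,\xi_L+d_0]$ contains $y$ and has length at most $d_{L+1}$. Its $F$-value is therefore at most $R_jZ=2^{u_j+2H}$, which bounds the powers of two used below.

In case (a), consider a rising rung $i$ and let $D=F(\xi_{i-1})-a$. Then $0\le D<F(I_i)$, so there is a power of two $2^u\in(D,D+F(I_i)]$. The index $a+2^u$ lies in $(F(\xi_{i-1}),F(\xi_i)]$.

In case (b), consider a falling rung $i<L$ and let $D=a-F(\xi_i)$. Then $1\le D<F(I_i)$, so there is a power of two $2^u\in[D,D+F(I_i))$. The index $a-2^u$ lies in $(F(\xi_{i-1}),F(\xi_i)]$.

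In both cases, \eqref{eq:dom} shows that $S_j(a)$ meets all but at most $2^\kappa$ of the intervals $[\tau_{\xi_{i-1}},\tau_{\xi_i}]$. Lemma~\ref{lem:mark} gives $C_s(\tau,\xi)\subseteq\Lambda_j(a)$, which proves \eqref{eq:cover}.

Now fix $j$ and one of the two cases. Different $\xi$ then have different centres. Each centre has $\cl(y,d_0)=j$, so it lies in an interval $I$ with $|I|\le d_0$ and $F(I)>R_{j-1}|I|$. Take a minimal subfamily of these intervals with the same union. It covers each integer at most twice.

Assign each $\xi$ to an interval $I=(i,i']$ of the subfamily that contains its centre. Spread one unit of weight for $\xi$ evenly over the $F(I)$ indices $a\in(F(i),F(i')]$. These are indices of $p$, and \eqref{eq:cover} applies to each of them. At most $|I|$ units are assigned to $I$, so every index receives weight at most $2/R_{j-1}$.

Summing over both cases and all $j$, the measures $\mix(\tau,\xi)$ of this second kind add up to at most $\sum_a\sum_j(4/R_{j-1})\one_{\Lambda_j(a)}$, pointwise. Averaging over $g$ and $c$, and adding back the discarded mass, gives $\|(\nu_\tau-\rho_p)_+\|\le3\delta r+f$.
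\end{proof}

\section{Conclusion and Future Work}

Any constant slack in Hall's condition lets a cuckoo hash table process insertions and deletions in nearly constant expected amortised time, whatever the hash functions are. The proof combines a smoothing argument, which shows that a slowly changing fractional placement exists, with an algorithm that competes with every such placement. The rounding step, Proposition~\ref{prop:walk}, assumes nothing about degrees or expansion and may be useful in other matching problems.

Several questions remain. We do not know whether the logarithmic loss against adaptive adversaries is necessary when the slack is small. We have not optimised the function of $\log^*m$, and a bound of this kind that is also polynomial in $k/\eps$ would be valuable. For compact dictionaries, the most pressing task is to reduce the auxiliary memory, ideally to a few bits per slot.

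\end{document}
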